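\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sU}{{\mathcal U}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HH}{{\mathbb H}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
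\newcommand{\Spf}{\mathrm{Spf}\,}

\title[Shimura curves and periodicity at one prime]{Characterization of Shimura curves and of Beauville's numbers via periodicity at one prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a rank two $F$-isocrystal with distinct generic slopes on a hyperbolic curve over $\F_{q^2}$, $q$ odd, has as many points of scalar Frobenius as the Drinfeld--Vl\u{a}du\c{t} bound permits only if the curve is the reduction of a Shimura or modular curve. This characterizes Beauville's algebraic numbers by the uniformizing Higgs bundle at a single prime. It also shows that optimal towers attached to rank two local systems with cusps are modular. The main step is to construct a Hecke correspondence out of Frobenius.
\end{abstract}
\maketitle

\section{Introduction}

Beauville \cite{Be} determined the semistable families of elliptic curves over $\P^1$ that have exactly four singular fibers. If these fibers lie over $0,1,\lambda,\infty$, then, up to the six substitutions generated by $1-\lambda$ and $1/\lambda$,
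\[
\lambda\in\{-1,\quad 9,\quad (1+\sqrt{-3})/2,\quad (-123-55\sqrt5)/2\}.
\]
Li and Sheng \cite{LS} call these \emph{Beauville's algebraic numbers}. They proved that for such $\lambda$ the uniformizing Higgs bundle
\[
E_\lambda=\sO(1)\oplus\sO(-1),\qquad
\theta_\lambda:\sO(1)\xrightarrow{\ \sim\ }\sO(-1)\otimes\Omega^1_{\P^1}(0+1+\lambda+\infty)
\]
is periodic modulo almost all primes, and they conjectured the converse.

Behind their conjecture lies a general problem: how can one tell from Frobenius that a curve is modular? Periodicity at one prime is not enough, since it holds on the canonical liftings of a general curve \cite{Mo96,LSYZ}. But modular curves have a further property, which goes back to Deuring. On a suitable model their supersingular points are rational over $\F_{p^2}$, and Frobenius acts there by a scalar. We show that this property alone forces both periodicity and modularity.

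Let $q$ be a power of an odd prime $p$. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_{q^2}$, let $D\subset X$ be a reduced divisor, possibly empty, and put $U=X-D$. We assume that
\[
\chi:=2g-2+\deg D>0.
\]
Write $X'=X^{(q)}$, and let $F:X\to X'$ and $F':X'\to X$ be the relative $q$-Frobenius morphisms. For $S\subset U(\F_{q^2})$, let $T_S\to X\times X'$ be the nodal curve obtained by gluing the graph of $F$ to the transposed graph of $F'$ at the points $(x,F(x))$, $x\in S$. Logarithmic $F$-isocrystals and their conjugates are recalled in \S2.

\begin{theorem}\label{main}
Let $\sE$ be a rank two logarithmic $F$-isocrystal on $(X,D)$ whose generic slopes are distinct. Let $S\subset U(\F_{q^2})$ be the set of points at which its Frobenius is a scalar. Then
\[
|S|\le (q-1)\chi/2 .
\]
If equality holds, then $(X,D)$ has a smooth lifting $(\sX,\sD)$ over the ring of integers $\sO$ of a $p$-adic field with the following properties.
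\begin{itemize}
\item[(i)] For every embedding $\sO\to\C$ one has $(\sX-\sD)(\C)=\HH/\Gamma$, where $\Gamma\subset\PSL_2(\R)$ is an \emph{arithmetic} lattice.
\item[(ii)] $T_S$ lifts to a correspondence between $\sX$ and a lifting of $X'$. On the generic fiber, away from the cusps, it is a Hecke correspondence of degree $q+1$.
\item[(iii)] The connection defined on $\sX$ by a conjugate of $\sE$ is projectively the uniformizing connection.
\end{itemize}
If moreover $D\neq\emptyset$, then $q=p$.
\end{theorem}

Thus, in the equality case, $U$ is the reduction of a Shimura curve if $D=\emptyset$ and of a modular curve otherwise. Here any quotient of $\HH$ by an arithmetic lattice counts as such a curve. Statement (ii) is the Eichler--Shimura congruence relation. We make no assumption on the field of Frobenius traces, and we do not assume that $\sE$ comes from a family of varieties.

For the projective line minus four points we obtain the following.

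\begin{theorem}\label{beauville}
Let $p$ be an odd prime and let $\lambda\in W(\F_{p^2})$ with $\lambda\not\equiv0,1 \pmod p$. Suppose that
\begin{itemize}
\item[(i)] $(E_\lambda,\theta_\lambda)$ is one-periodic over $W(\F_{p^2})$, that is \cite{LSYZ}, it is the associated graded of a logarithmic Fontaine--Faltings module $(H,\nabla,\Fil,\phi)$;
\item[(ii)] $\phi^2$ is a scalar at $p-1$ points of $\P^1(\F_{p^2})-\{0,1,\lambda,\infty\}$.
\end{itemize}
Then $\lambda$ is one of Beauville's algebraic numbers. Conversely, each of these numbers satisfies (i) and (ii) at every prime $p\equiv1\pmod{360}$.
\end{theorem}

The constant in Theorem \ref{main} is familiar. If $s$ rational points split completely in an infinite tame tower over $U$, then $s\le(q-1)\chi/2$ by the bound of Ihara and Drinfeld--Vl\u{a}du\c{t} \cite{Ih81,DV}. Towers of Shimura curves reach this bound. Whether the extremal case must be modular has been asked by Ihara (see \cite{Ih82,Ih19}) and, for recursive towers, by Elkies \cite{El}. We answer this for the towers defined by the following local systems.

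\begin{theorem}\label{tower}
Let $D\ne\emptyset$ and let $l\ne p$ be a prime. Let $\V$ be an irreducible rank two $\overline\Q_l$-local system on $U$, with determinant $\overline\Q_l(-1)$ and with nontrivial unipotent monodromy at each point of $D$. Then the trace of Frobenius equals $\pm2q$ at no more than $(q-1)\chi/2$ rational points. If there are that many, then $q=p$, the curve $U$ is the reduction of $\HH/\Gamma$ with $\Gamma$ commensurable with $\PSL_2(\Z)$, and the geometric monodromy of $\P(\V)$ is given by the inclusion $\Gamma\subset\PGL_2(\Q)$.
\end{theorem}

In particular, the tower cut out by $\P(\V)$ reaches the Drinfeld--Vl\u{a}du\c{t} bound only if it is a tower of modular curves.

The closest earlier result is a criterion of Krishnamoorthy \cite{Kr}. He proves that a proper curve is the reduction of a Shimura curve when three things are given: a rank two local system with rational traces, the versality everywhere of the associated Barsotti--Tate group, and an \'etale correspondence without a core that preserves the local system. In Theorem \ref{main} the versality and the correspondence are conclusions. The theorem may also be read as a converse to the mass formula for Shimura curves in \cite{KS}, and as an analogue in characteristic $p$ of the characterization by the Arakelov equality in \cite{VZ}.

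We use several known ideas. The curve $T_S$ and the problem of lifting it are Ihara's \cite{Ih79,Ih82}. Lifting a curve so that a Hodge filtration lifts with it is the method of Mochizuki \cite{Mo96} and Xia \cite{Xi}. The canonical lifting of Frobenius on the ordinary locus goes back to Deligne, Tate and Dwork \cite{Dw}. The passage from a correspondence to arithmeticity, through a theorem of Margulis, is as in \cite{Mo98,Kr}.

\begin{remark}
We do not prove the conjecture of \cite{LS}, whose hypothesis is periodicity modulo almost all primes. Theorem \ref{beauville} uses one prime, but to all $p$-adic orders and together with condition (ii). We also do not treat higher rank. Finally, the hypothesis $D\neq\emptyset$ in Theorem \ref{tower} gives access to an abelian scheme, which we use to pass from scalar Frobenius on $\V$ to scalar Frobenius on a crystalline companion.
\end{remark}

Section 2 defines periodicity with ramified coefficients. Section 3 proves the inequality of Theorem \ref{main} and shows that equality makes the uniformizing Higgs bundle periodic. Section 4 constructs the Hecke correspondence. The three theorems are deduced in Section 5.

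\section{Logarithmic $F$-isocrystals and periodicity}

Put $k=\F_{q^2}$, $W=W(k)$ and $\omega=\Omega^1_X(\log D)$, so that $\deg\omega=\chi$. For a power $\nu$ of $p$, let $F_\nu:X\to X^{(\nu)}$ be the relative Frobenius. Put $\Fr=F'\circ F$. Let $K$ be a finite extension of $W[1/p]$, with ring of integers $\sO$ and uniformizer $\pi$. A bar denotes reduction modulo $\pi$. We base change $X$ and these morphisms to $\sO/\pi$ without changing the notation.

A \emph{logarithmic $F$-isocrystal} on $(X,D)$ is a convergent logarithmic isocrystal $\sE$ over some such $K$, with nilpotent residues, together with a $K$-linear isomorphism $\Phi:\Fr^*\sE\to\sE$. Equivalently, it is an overconvergent $F$-isocrystal on $U$ with unipotent local monodromy \cite[Theorem 6.4.5]{Ke}. For $x\in U(k)$ we write $\Phi_x$ for the induced automorphism of the fiber $\sE_x$.

On the generic fiber of any smooth lifting $(\sX,\sD)$, the isocrystal gives a vector bundle of degree zero with a logarithmic connection $\nabla$. A \emph{chart} is an affine open formal subscheme $\sU$ with an \'etale coordinate $t$ such that $\sD\cap\sU=\{t=0\}$. On a chart put
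\[
\partial=t\frac{d}{dt},\qquad \partial^{[n]}=\binom{\partial}{n},\qquad \nabla^{[n]}=\binom{\nabla_\partial}{n}.
\]
The Leibniz rule reads $\nabla^{[n]}(fv)=\sum_{i+j=n}\partial^{[i]}f\cdot\nabla^{[j]}v$. Let $g_1,g_2$ be maps to a chart with the same reduction and with $g_2^*t=(1+\xi)g_1^*t$, $|\xi|<1$. Then the Taylor series
\begin{equation}\label{taylor}
g_2^*v\longmapsto\sum_{n\ge0}\xi^n\,g_1^*(\nabla^{[n]}v)
\end{equation}
converges and identifies $g_2^*\sE$ with $g_1^*\sE$. These identifications are transitive. They are used to change the lifting and to define pullback by Frobenius.

For every $\nu$ there is an $F$-isocrystal $\sE_\nu$ on $X^{(\nu)}$ with $F_\nu^*\sE_\nu\cong\sE$. To get it, pull $\sE$ back along a map $X^{(\nu)}\to X$ whose composite with $F_\nu$ is a power of $\Fr$. Choose an automorphism of $\overline\Q_p$ that induces the $\nu$-th power map on $k$, and use its inverse to transport $\sE_\nu$ to $X$. We call the result a \emph{conjugate} of $\sE$. It has scalar Frobenius at the same points as $\sE$.

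A \emph{lattice} in $\sE$ is a vector bundle $M$ on $\sX$ with generic fiber $\sE$. As $\sX$ is a regular surface, lattices correspond bijectively to lattices over the completed local ring at the generic point of $X$. The \emph{level} of $M$ is
\[
\nu(M)=\inf\{n\ge1:\nabla^{[n]}M\not\subset M\}.
\]
The condition $\nu(M)>n$ says that \eqref{taylor} preserves $M$ modulo $\xi^{n+1}$. It is therefore independent of the chart, and it can be tested at the generic point.

\begin{lemma}\label{level}
A finite level $\nu=\nu(M)$ is a power of $p$. If $\nu>1$, then $p\nabla^{[\nu]}M\subset M$.
\end{lemma}
\begin{proof}
For $0<i<\nu$, the polynomial $\binom{z}{i}\binom{z}{\nu-i}-\binom{\nu}{i}\binom{z}{\nu}$ is an integral combination of the $\binom zn$ with $n<\nu$. Hence $\binom{\nu}{i}\nabla^{[\nu]}$ preserves $M$. If $\nu$ is not a power of $p$, some $\binom\nu i$ is prime to $p$, which is impossible. If it is, take $i=\nu/p$.
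\end{proof}

Suppose now that the lifting comes from $W$, and lift $X^{(\nu)}$ by twisting with the Frobenius of $W$. Local liftings of $F_\nu$ defined over $W$ are congruent modulo $p$, and $p^n/n!\in p\Z_p$ for $n\geq1$. So a lattice $M\subset\sE_\nu$ of level $>1$ has a well-defined pullback $F_\nu^*M$, whose reduction is $F_\nu^*\overline M$.

A lattice has level $>p^e$ exactly when it is stable under Berthelot's ring $\sD^{(e)}$ of differential operators. His Frobenius descent theorem \cite[Th\'eor\`emes 2.3.6, 4.1.3]{Ber}, applied on a dense open subset of $U$, therefore says the following.

\begin{lemma}[Berthelot]\label{descent}
The map $M\mapsto F_\nu^*M$ is a bijection from the lattices of level $>1$ in $\sE_\nu$ to the lattices of level $>\nu$ in $\sE$. It preserves and reflects inclusions, and it multiplies levels by $\nu$.
\end{lemma}

From now on all isocrystals have rank two. Fix $\varpi\in\pi\sO$ dividing $p$. We consider a lattice $H$ of level $>1$ and a line subbundle $\Fil\subset H$ subject to two conditions.
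\begin{itemize}
\item[(a)] The Higgs field $\Fil\to(H/\Fil)\otimes\Omega^1_{\sX}(\log\sD)$ is an isomorphism.
\item[(b)] $\varpi^{n-1}\nabla^{[n]}H\subset\pi H$ for all $n\ge2$.
\end{itemize}
Globally, (a) says that the associated graded of $(H,\nabla,\Fil)$ is a uniformizing Higgs bundle, and then $\deg\Fil=\chi/2$. If $c$ is a local generator of $\Fil$, we write $\dot c=\nabla_\partial c$. By (a), $c$ and $\dot c$ form a basis of $H$.

\begin{lemma}\label{move}
Suppose (a) and (b) hold on a chart $\sU$. Let $B$ be a flat $\pi$-adically complete $\sO$-algebra, and let $g:\Spf B\to\sU$. For $u\in B$, let $g_u\equiv g\pmod\varpi$ be the map with $g_u^*t=(1+\varpi u)g^*t$. Then \eqref{taylor} gives an isomorphism $\epsilon_u:g_u^*H\to g^*H$ which is the identity modulo $\varpi$, and
\begin{equation}\label{linear}
\epsilon_u(c)\equiv c+\varpi u\,\dot c\pmod{\pi\varpi}.
\end{equation}
The map $u\mapsto\epsilon_u(g_u^*\Fil)$ is a bijection from $B$ to the set of line subbundles of $g^*H$ that are congruent to $g^*\Fil$ modulo $\varpi$.
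\end{lemma}
\begin{proof}
The congruences follow from (b). So the line $\epsilon_u(g_u^*\Fil)$ is spanned by $c+\varpi(u+\pi P(u))\dot c$, where $P$ is a restricted power series over $B$. The map $u\mapsto u+\pi P(u)$ is bijective by Hensel's lemma.
\end{proof}

\begin{definition}\label{periodic}
A \emph{periodic pair} on $(X,D)$ consists of the following data:
\begin{itemize}
\item smooth liftings over $\sO$ of $(X,D)\otimes_k\sO/\varpi$ and $(X',D')\otimes_k\sO/\varpi$, denoted $(\sX,\sD)$ and $(\sX',\sD')$, where $D'=D^{(q)}$;
\item filtered lattices $(H,\Fil)$ and $(H',\Fil')$ satisfying (a) and (b), in convergent logarithmic isocrystals $\sE$ and $\sE'$ with nilpotent residues;
\item isomorphisms $\phi:F^*\sE'\to\sE$ and $\phi':F'^*\sE\to\sE'$.
\end{itemize}
We require that
\begin{itemize}
\item[(c)] $H=\phi(F^*H'+\varpi^{-1}F^*\Fil')$ and $H'=\phi'(F'^*H+\varpi^{-1}F'^*\Fil)$.
\end{itemize}
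The Frobenius of the pair is $\Phi=\phi\circ F^*\phi'$.
\end{definition}

In (c) the pullbacks are formed with local logarithmic liftings of $F$ and $F'$ from $\sO/\varpi$ to $\sO$. Two such liftings differ by an operation $g\mapsto g_u$, so the choice does not matter, by Lemma \ref{move}. When $q=\varpi=p$, condition (c) is the strong divisibility of Fontaine--Faltings modules, and it expresses that the uniformizing Higgs bundle starts a periodic Higgs--de Rham flow.

\section{Periodicity in the extremal case}

Let $\sE$ and $S$ be as in Theorem \ref{main}, and put $s=|S|$. We assume $s>0$ and work on a lifting of $(X,D)$ that comes from $W$.

\begin{prop}\label{inequality}
We have $s\le(q-1)\chi/2$.
\end{prop}
\begin{proof}
\emph{Step 1: a ray of lattices.} Let $R$ be the completed local ring of $\sX$ at the generic point of $X$. By the slope filtration theorem \cite{Ka}, $\sE\otimes R[1/\pi]$ has a basis $v_1,v_2$ such that $v_1$ spans a line that is stable under $\nabla$ and $\Phi$ and carries the smaller slope. After multiplying $\Phi$ by a constant we have
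\[
\Phi(v_1)=\alpha v_1,\qquad\Phi(v_2)=\beta v_2+\gamma v_1,\qquad\alpha\in R^\times,\quad r:=\mathrm{ord}_\pi\beta>0 .
\]
The operators $\nabla^{[n]}$ are triangular in this basis. Their diagonal entries lie in $R$, because the Taylor series of a rank one isocrystal is an invertible function on the open unit disc with constant term $1$. Let $\gamma_n$ be the coefficient of $v_1$ in $\nabla^{[n]}v_2$.

Let $M_i$ be the lattice given by $Rv_1+R\pi^iv_2$. Its level $\nu_i$ is the least $n$ with $\pi^i\gamma_n\notin R$. So the sequence $\nu_i$ is nondecreasing and tends to infinity. After multiplying $v_2$ by a large power of $\pi$, we have
\begin{equation}\label{ray}
\nu_i>1\quad\text{and}\quad\Phi(\Fr^*M_i)=M_{i+r}\qquad\text{for all }i\ge0 .
\end{equation}

\emph{Step 2: degrees.} The sheaves $M_i/M_{i+1}$ are torsion free on $X$, since membership in a lattice can be tested at the generic point. Hence
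\[
N_i=M_{i+1}/\pi M_i\qquad\text{and}\qquad C_i=\pi M_{i-1}/\pi M_i
\]
are line subbundles of $\overline M_i$, and $\overline M_i/C_i=N_{i-1}$. They are generically distinct, so the natural map $h_i:N_i\to N_{i-1}$ is nonzero. Put $d_i=-\deg N_i=\deg C_{i+1}$. Then
\[
\deg\mathrm{div}(h_i)=d_i-d_{i-1},\qquad d_{i+r}=q^2d_i,\qquad h_{i+r}=\Fr^*h_i .
\]

\emph{Step 3: the points of $S$.} Let $x\in S$. Choose a $W$-point lifting $x$ and a local lifting of $\Fr$ that fixes it. The fibers of the $M_i$ at this point are lattices in $\sE_x$, and they form a walk in the Bruhat--Tits tree of $\PGL_2(K)$. By \eqref{ray} the walk has period $r$, because $\Phi_x$ is a scalar. It turns back at time $i$ exactly when $h_i(x)=0$.

A periodic walk spans a finite subtree, which has at least two leaves. So it turns back at least twice in each period. Let $s_i$ be the number of $x\in S$ with $h_i(x)=0$. Then
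\begin{equation}\label{turn}
0\le s_i\le s,\qquad s_1+\dots+s_r\ge2s .
\end{equation}
In particular $d_{i+r}>d_i$, and so $d_i>0$ for all $i$.

\emph{Step 4: two estimates.} The map $h_i$ commutes with the operators $\nabla^{[n]}$ for $n<\nu_{i-1}$. Suppose it has a zero of order $n$ at a point of $U$, with $0<n<\nu_{i-1}$, and let $v$ generate $N_i$ there. By the Leibniz rule $\nabla^{[n]}h_i(v)$ does not vanish at that point, whereas $h_i(\nabla^{[n]}v)$ does. This is absurd. So all levels are finite, and
\begin{equation}\label{zeros}
d_i-d_{i-1}\ge\nu_{i-1}s_i .
\end{equation}

Given $i$, let $j\ge i$ be the last index with $\nu_j=\nu_i$, and put $\nu=\nu_j$. Then $\nabla^{[\nu]}$ preserves $M_{j+1}$, and the lower operators preserve $C_{j+1}$. The leading term of the Taylor expansion of $C_{j+1}$ is therefore a linear map
\[
C_{j+1}\longrightarrow(\overline M_{j+1}/C_{j+1})\otimes\omega^{\nu},
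\]
induced by $\nabla^{[\nu]}$. It is nonzero, because $\pi^{j+1}\gamma_\nu$ is a unit. Hence
\begin{equation}\label{arakelov}
2d_i\le2d_j\le\nu_i\chi .
\end{equation}

\emph{Step 5: conclusion.} By \eqref{zeros} and \eqref{arakelov} we have $d_i/d_{i-1}\ge1+2s_i/\chi$. Using the concavity of the logarithm and \eqref{turn}, we get
\begin{equation}\label{product}
q^2=\prod_{i=1}^r\frac{d_i}{d_{i-1}}\ge\prod_{i=1}^r\Big(1+\frac{2s_i}{\chi}\Big)\ge\prod_{i=1}^r\Big(1+\frac{2s}{\chi}\Big)^{s_i/s}\ge\Big(1+\frac{2s}{\chi}\Big)^2 .
\end{equation}
This is the stated bound.
\end{proof}

\begin{prop}\label{extremal}
If $s=(q-1)\chi/2$, then a conjugate of $\sE$, with its Frobenius rescaled by a constant, underlies a periodic pair. If moreover $D\ne\emptyset$, then $q=p$.
\end{prop}
\begin{proof}
\emph{Step 1: the shape of the ray.} Equality holds throughout \eqref{product}. So each $s_i$ is $0$ or $s$, and exactly two of them in each period equal $s$. Each walk then runs back and forth along a segment. Thus $r=2m$ is even, and the indices with $s_i=s$ form a progression with difference $m$. Call them the \emph{turning indices}.

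If $i$ is not a turning index, then $d_i=d_{i-1}$ and $h_i$ is an isomorphism. If $j$ is one, then $d_j=qd_{j-1}$ and $2d_{j-1}=\nu_{j-1}\chi$. In that case, for $j-m\le i<j$,
\[
2d_i\le\nu_i\chi\le\nu_{j-1}\chi=2d_{j-1}=2d_i .
\]
Fix a turning index $j\ge m$ and put $\nu=\nu_{j-1}$. We obtain
\begin{equation}\label{levels}
\nu_i=q^e\nu\qquad\text{for }j+(e-1)m\le i<j+em,\quad e\ge0 .
\end{equation}

Put $\varpi=\pi^m$. By Lemma \ref{level} applied to $M_{j-m}$, we have $p\pi^{j-m}\gamma_\nu\in R$. Since $\pi^j\gamma_\nu$ is a unit, $\varpi$ divides $p$.

The reduction of the inclusion $M_j\subset M_{j-m}$ is the composite
\[
\overline M_j\twoheadrightarrow N_{j-1}\xrightarrow{\ \sim\ }\cdots\xrightarrow{\ \sim\ }N_{j-m}\subset\overline M_{j-m},
\]
which vanishes nowhere. So the inclusion is locally $\mathrm{diag}(1,\varpi)$. Therefore $P_j=\varpi M_{j-m}/\varpi M_j$ is a line subbundle of $M_j/\varpi$. It lifts $C_j$, and
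\begin{equation}\label{modify}
M_{j-m}=M_j+\varpi^{-1}P_j .
\end{equation}
The same holds at all later turning indices.

\emph{Step 2: descent.} By \eqref{levels} and Lemma \ref{descent}, $M_{j+em}=F_\nu^*M^e$ for a lattice $M^e\subset\sE_\nu$ of level $q^{e+1}$. Put $M=M^0$. Since $M\supset M^e\supset\varpi^eM$, we have
\[
\varpi^e\nabla^{[n]}M\subset M\qquad\text{for }n<q^{e+1}.
\]
As $q\ge3$, we have $\lfloor\log_qn\rfloor<n-1$ for all $n\geq2$. So $M$ satisfies (b).

Next we descend $P_j$. Lift $F_\nu$ locally by $t\mapsto t^\nu$. The Taylor series of a pulled back section is obtained by substituting $(1+\xi)^\nu-1$ for $\xi$, and this is divisible by $p$ modulo $\xi^\nu$. So the operators $\nabla^{[n]}$ with $0<n<\nu$ kill the pulled back sections of $M_j/\varpi=F_\nu^*(M/\varpi)$. These operators preserve $P_j$. Hence the slope of $P_j$ in a pulled back basis is killed by $\partial^{[n]}$ for $0<n<\nu$, and so it is a pulled back function. Thus $P_j=F_\nu^*P$ for a line subbundle $P\subset M/\varpi$.

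The line $\overline P$ has degree $d_{j-1}/\nu=\chi/2$. It is not horizontal. Otherwise the lattice $M+\pi^{-1}\overline P$ would have level $>1$, and its pullback $M_{j-1}$ would have level $>\nu$. So the Higgs field of $\overline P$ is a nonzero map between line bundles of the same degree, hence an isomorphism.

In the same way $(M_{j+m},P_{j+m})$ is the pullback by $F_{q\nu}$ of a pair $(M',P')$ on $X^{(q\nu)}$ with the same properties. Here $M'$ is a lattice in $\sE'=F'^*\sE_\nu$, where $F$ and $F'$ now refer to the curve $X^{(\nu)}$. Take for $\phi$ the Frobenius of $\sE_\nu$, and for $\phi'$ the identity. By \eqref{ray}, $(M_{j+2m},P_{j+2m})$ is the image of $\Fr^*(M_j,P_j)$. So \eqref{modify} at the indices $j+m$ and $j+2m$ descends to
\begin{equation}\label{strong}
M=\phi(F^*M'+\varpi^{-1}F^*P'),\qquad M'=\phi'(F'^*M+\varpi^{-1}F'^*P).
\end{equation}
After conjugation we may regard all of this as lying on $X$ and $X'$.

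\emph{Step 3: changing the lifting.} Cover the given lifting by charts $\sU_\alpha$, and on each of them lift $P$ to a line subbundle $\Fil_\alpha\subset M$. Conditions (a) and (b) hold on each chart. By Lemma \ref{move}, there is a unique logarithmic automorphism $g_{\alpha\beta}$ of $\sU_\alpha\cap\sU_\beta$, congruent to the identity modulo $\varpi$, whose Taylor isomorphism carries $g_{\alpha\beta}^*\Fil_\beta$ to $\Fil_\alpha$. By uniqueness the $g_{\alpha\beta}$ form a cocycle.

Glue the charts by the $g_{\alpha\beta}$, and glue $M$ by the Taylor isomorphisms. We get a new formal lifting $(\sX,\sD)$, which is algebraic because it is a proper curve. On it we get a lattice $H$ with a global subbundle $\Fil$. Do the same on $X'$. Nothing has changed modulo $\varpi$, so \eqref{strong} gives (c).

\emph{Step 4: cusps.} At a point of $D$ the residue $N$ of $\nabla$ on $M$ satisfies $N^2=0$, and $\overline N\neq0$ by (a). The operator $\nabla^{[p]}$ acts on that fiber as $\binom Np=N/p$, which is not integral. So $M$ has level $p$. Its level is $q$, and hence $q=p$.
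\end{proof}

\section{Hecke correspondences from Frobenius}

In this section we fix a periodic pair, and a set $S\subset U(k)$ of $(q-1)\chi/2$ points at which $\Phi$ is a scalar. We write $T=T_S$ and $S'=F(S)$, and we view $\sX$ and $\sX'$ as formal schemes.

By (c), $\phi:F^*H'\to H$ is locally $\mathrm{diag}(1,\varpi)$. Its reduction has kernel $F^*\overline\Fil{}'$, and its image is a horizontal line subbundle. So it induces a \emph{Hasse invariant}
\[
h:F^*(\overline H{}'/\overline\Fil{}')\longrightarrow\overline H/\overline\Fil ,
\]
which is nonzero by (a). Define $h'$ on $X'$ in the same way.

\begin{lemma}\label{hasse}
The divisors of $h$ and $h'$ are $S$ and $S'$. For $x\in S$, the scalar $\Phi_x$ lies in $\varpi\sO^\times$.
\end{lemma}
\begin{proof}
Choose $\sO$-points lifting $x$ and $F(x)$ from $\sO/\varpi$, and local liftings of $F$ and $F'$ that exchange them. On the fibers at these points, $\phi\phi'$ and $\phi'\phi$ both equal the scalar $\Phi_x$. Taking determinants gives $\Phi_x\in\varpi\sO^\times$.

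Hence both composites vanish modulo $\pi$. The image of $\overline\phi$ at $x$ thus lies in the kernel of $\overline\phi{}'$, which is $\overline\Fil$. So $h(x)=0$, and likewise $h'(F(x))=0$. Both divisors have degree $(q-1)\chi/2=|S|$, and the lemma follows.
\end{proof}

\begin{lemma}\label{canonical}
There is a unique logarithmic lifting $\widetilde F:\sX-S\to\sX'-S'$ of $F$ such that $\phi(\widetilde F^*\Fil')=\varpi\Fil$. The same holds for $F'$. Uniqueness also holds on every open subset.
\end{lemma}
\begin{proof}
Choose a local lifting $F_0$. By (c), the sections $\varpi^{-1}\phi(c')$ and $\phi(\dot c')$ form a basis of $H$. Write
\[
c=\alpha\,\varpi^{-1}\phi(c')+\beta\,\phi(\dot c').
\]
Then $\overline\alpha$ is a unit multiple of $h$, so $\alpha$ is a unit away from $S$. There $\phi^{-1}(\varpi c)=\alpha c'+\varpi\beta\dot c'$ spans a line subbundle of $F_0^*H'$ that is congruent to $F_0^*\Fil'$ modulo $\varpi$. Lemma \ref{move} gives a unique local solution, and the local solutions glue.
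\end{proof}

The graphs of $\widetilde F$ and $\widetilde F'$ lift $T$ away from its nodes. The key point is that they join up at the nodes.

\begin{prop}\label{hecke}
There is a flat projective curve $\sT$ over $\sO$ with special fiber $T$, together with finite flat maps $p_1:\sT\to\sX$ and $p_2:\sT\to\sX'$ of degree $q+1$, which extends the graphs of $\widetilde F$ and $\widetilde F'$. Its generic fiber is smooth and geometrically connected. The sets $p_1^{-1}\sD$ and $p_2^{-1}\sD'$ coincide, and both maps are \'etale on the complement $\sT_K^\circ$ of this set in $\sT_K$.
\end{prop}
\begin{proof}
\emph{Step 1: a neighborhood of a node.} Fix $x\in S$. Choose charts around $x$ and $F(x)$ with invertible coordinates $t$ and $t'$, and local liftings $F_0$ and $F_0'$ of $F$ and $F'$. On $\sX\times\sX'$, with projections $p_1$ and $p_2$, put
\[
a=\frac{t'}{F_0^*t'}-1,\qquad b=\frac{t}{F_0'^*t}-1 .
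\]
The graphs of $F$ and $F'$ cross transversally at $(x,F(x))$, because $dF=0$ and $dF'=0$. Choose an affine open neighborhood $\Spf A$ of this point on which $a$ and $b$ define the graphs of $F_0$ and $F_0'$, and in which these have no other intersection. Set
\[
B=A\langle w\rangle/(ab-\varpi w).
\]
The ring $B$ is flat over $\sO$, and its generic fiber is the affinoid $\{|ab|\le|\varpi|\}$. Its reduction is $\overline B=A_T[w]$, where $A_T=\overline A/(ab)$ is the ring of a neighborhood of the node in $T$. In particular $\overline B$ is reduced.

\emph{Step 2: gluing the two Frobenius structures.} Through \eqref{taylor}, $\phi$ gives a horizontal isomorphism $\iota:p_2^*\sE'\to p_1^*\sE$ on the tube $\{|a|<1\}$. Likewise $\phi'$ gives $\iota':p_1^*\sE\to p_2^*\sE'$ on $\{|b|<1\}$.

The two tubes meet in the residue bidisc of the node. There $\iota\iota'$ is a horizontal automorphism, namely $\Phi_x$. By hypothesis it is a scalar $\delta$. Hence $\iota$ and $\delta\iota'^{-1}$ agree on the overlap. Our affinoid is the union of its subdomains $\{|a^2|\le|\varpi|\}$ and $\{|b^2|\le|\varpi|\}$, so the two maps glue to a horizontal isomorphism on all of it. We still call it $\iota$. Define $f\in B[1/\pi]$ by
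\[
c\wedge\iota(c')=\varpi f\cdot c\wedge\dot c .
\]
The equation $f=0$ says that $\iota$ matches the two Hodge filtrations.

\emph{Step 3: $f$ is integral, and $\overline f$ is linear in $w$.} On the open subset of $\Spf B$ where $b$ is invertible, we have $a=\varpi u$ with $u=w/b$. By \eqref{linear},
\[
\varpi^{-1}\iota(c')\equiv\varpi^{-1}\phi(c')+u\,\phi(\dot c')\pmod{\pi H}.
\]
So $f$ is integral there, and
\begin{equation}\label{branch}
\overline f=h_0+(h/b)\,w .
\end{equation}
Here $h_0$ and $h$ are the reductions of $c\wedge\varpi^{-1}\phi(c')$ and $c\wedge\phi(\dot c')$, divided by $c\wedge\dot c$. Thus $h$ is the Hasse invariant.

Both $h_0$ and $h$ are regular at $x$. They do not both vanish there, since $\varpi^{-1}\phi(c')$ and $\phi(\dot c')$ form a basis. By Lemma \ref{hasse}, $h$ has a simple zero at $x$. The restriction of $b$ to the graph of $F$ also has a simple zero there. So both coefficients in \eqref{branch} are regular and nonzero at the node.

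On the open subset where $a$ is invertible, we have $f=-(\delta/\det\iota')f'$, where $f'$ is defined like $f$ with the roles of $\sX$ and $\sX'$ exchanged. By Lemmas \ref{hasse} and \ref{move}, $\delta/\det\iota'$ is a unit. Its reduction is independent of $w$, and is regular and nonzero at the node. Hence $\overline f$ has the same shape on this branch.

These two open subsets are together dense in $\mathrm{Spec}\,\overline B$, and $\overline B$ is reduced. It follows that $f\in B$, and that $\overline f=f_0+f_1w$ with $f_0,f_1\in A_T$ nonzero at the node. After shrinking $\Spf A$ we may assume that $f_0$ and $f_1$ are units.

\emph{Step 4: the curve.} Now $B/(f)$ is flat over $\sO$, with reduction $A_T$. Where $b$ is invertible, $p_1$ identifies $\Spf B/(f)$ with an open subset of $\sX-S$. There $p_2$ is a lifting of $F$ that matches the Hodge filtrations, so it equals $\widetilde F$ by Lemma \ref{canonical}. The same holds on the other branch.

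So these pieces, one for each $x\in S$, glue with the two graphs to a flat formal curve $\sT$ with special fiber $T$. The maps $p_1$ and $p_2$ are finite flat of degree $q+1$, because this is so on $T$. In particular $\sT$ is algebraic. Its generic fiber is geometrically connected, since $T$ is geometrically connected and reduced.

\emph{Step 5: \'etaleness.} Let $z$ be a point of $\sT_K$ that does not lie over a cusp. In a formal neighborhood of $z$ in $\sX_K\times\sX'_K$, trivialize $p_1^*\sE$ and $p_2^*\sE'$ by horizontal frames that correspond under the isomorphism induced by $\phi$ or $\phi'$. Then $\Fil$ and $\Fil'$ define maps $\tau$ and $\tau'$, from neighborhoods of $p_1(z)$ and $p_2(z)$, to one and the same projective line. Both are \'etale by (a). By construction $\sT_K$ is given near $z$ by the equation $\tau=\tau'$. So both projections are \'etale at $z$.

Over the cusps, $\sT$ is the graph of a logarithmic lifting of $F$ or $F'$. This gives the remaining assertions.
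\end{proof}

\begin{theorem}\label{arithmetic}
The lifting $(\sX,\sD)$ satisfies (i) and (ii) of Theorem \ref{main}, and $(H,\nabla,\Fil)$ defines the uniformizing projective structure.
\end{theorem}
\begin{proof}
Fix an embedding $\overline K\to\C$. By Proposition \ref{hecke} we may uniformize the curves $\sX-\sD$, $\sX'-\sD'$ and $\sT_K^\circ$ as $\HH/\Gamma$, $\HH/\Gamma'$ and $\HH/\Gamma_0$, where $\Gamma_0$ has index $q+1$ in both $\Gamma$ and $\Gamma'$. The group $\Lambda=\langle\Gamma,\Gamma'\rangle$ commensurates $\Gamma$.

Suppose that $[\Lambda:\Gamma]$ is finite. Then the equivalence relation on $\HH/\Gamma$ generated by the correspondence has classes of bounded size. Now $\widetilde F'\circ\widetilde F$ is a finite flat endomorphism of $\sX-S$ of degree $q^2$. It is \'etale on the generic fiber away from the cusps. So a point of that generic fiber which is not a cusp has $q^{2n}$ distinct preimages under the $n$-th iterate, and they are all equivalent. This is a contradiction.

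Hence $\Gamma$ has infinite index in its commensurator. By the theorem of Margulis \cite[Chapter IX]{Ma}, such a lattice is arithmetic. This proves (i) and (ii). The group $\Lambda$ is not discrete and contains a lattice, so it is dense in $\PSL_2(\R)$.

By Step 5 above, the projective structures defined by $(H,\Fil)$ and $(H',\Fil')$ have the same pullback to $\sT_K^\circ$. Their common Schwarzian on $\HH$ is therefore a holomorphic quadratic differential invariant under $\Lambda$. It is then invariant under $\PSL_2(\R)$, so it is zero.
\end{proof}

\section{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
The inequality is Proposition \ref{inequality}. If equality holds, Proposition \ref{extremal} gives a periodic pair whose Frobenius is a scalar on $S$, and it gives $q=p$ when $D\neq\emptyset$. Now apply Theorem \ref{arithmetic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{beauville}]
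Assume (i) and (ii). Take $q=\varpi=p$, and let $(\sX,\sD)$ be $(\P^1_W,\,0+1+\lambda+\infty)$. Let the primed objects be the twists of the given ones by the Frobenius of $W$. Condition (a) holds by the definition of $\theta_\lambda$. Condition (b) holds because $p^{n-1}/n!\in p\Z_p$ for $n\ge2$. Condition (c) is strong divisibility. So we have a periodic pair, with $\Phi=\phi^2$ and $\chi=2$. By Theorem \ref{arithmetic}, for any embedding $W\to\C$,
\[
\P^1(\C)-\{0,1,\lambda,\infty\}=\HH/\Gamma\qquad\text{with $\Gamma$ arithmetic.}
\]

Since $\Gamma$ has cusps, we may assume that it is commensurable with $\PSL_2(\Z)$. Then it lies in $\PGL_2(\Q)$. It is free on three parabolic elements, and we lift these to unipotent elements of $\SL_2(\Q)$. The lifted group is commensurable with $\SL_2(\Z)$, so it preserves a lattice. We may thus assume that it lies in $\SL_2(\Z)$. Comparing areas gives $[\PSL_2(\Z):\Gamma]=12$.

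The universal elliptic curve over $\HH/\Gamma$ has fibers of type $I_n$ at three cusps, and a fiber of type $I_n$ or $I_n^*$ at the fourth. The widths $n$ add up to $12$, so the Euler number of the elliptic surface is $12$ or $18$. It must be divisible by $12$. Hence the family is semistable, and $\lambda$ is one of Beauville's numbers.

Conversely, each of Beauville's families is the universal family for a congruence subgroup of level $N\in\{3,4,5,6,8,9\}$ that does not contain $-1$ \cite{Be}. Let $p\equiv1\pmod{360}$. Then the modular curve has a smooth model over $\Z_p$, with disjoint rational cusps and a semistable universal family \cite{DR}. Its Gauss--Manin system is a logarithmic Fontaine--Faltings module \cite[Theorem 6.2]{Fa}, and its Kodaira--Spencer map is an isomorphism. This gives (i).

By Igusa's theorem there are $p-1$ supersingular points. Every supersingular elliptic curve has a model over $\F_{p^2}$ with Frobenius $p$. As $p\equiv1\pmod N$, all level structures on this model are rational. So these points are $\F_{p^2}$-rational and $\phi^2=p$ there. This gives (ii).
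\end{proof}

\begin{proof}[Proof of Theorem \ref{tower}]
We use a theorem of Drinfeld, in the form stated in \cite[\S2]{KP}. It says that $\V$ is a summand of the $l$-adic $H^1$ of an abelian scheme $A\to U$, that $A$ has multiplication by the trace field $E$ of $\V$ with $[E:\Q]=\dim(A/U)$, and that $A$ is totally degenerate at the cusps. Since the local monodromy is unipotent, $A$ is semistable, and so it has a logarithmic Dieudonn\'e crystal \cite{KT}.

Let $\sE$ be the summand of this crystal belonging to an embedding of $E$ in a large $p$-adic field. It has rank two. Its generic slopes are distinct, because total degeneration makes $A$ generically ordinary.

Suppose the trace at $x\in U(k)$ is $\pm2q$. The Frobenius endomorphism of $A_x$ is semisimple, and its characteristic polynomial over $E$ is $(z\mp q)^2$. So it equals $\pm q$, and it acts by a scalar on both $\V_x$ and $\sE_x$. Theorem \ref{main} now gives every assertion except the last one.

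For the last one, put $\V'=F'^*\V$. The pullbacks of $\V$ and $\V'$ are canonically isomorphic on each component of $T_S$, away from the cusps. At a node the two isomorphisms differ by Frobenius, which is a scalar. So the pullbacks of $\P(\V)$ and $\P(\V')$ to $T_S$ are isomorphic. Tame covers lift uniquely from $X$, $X'$ and $T_S$ to $\sX$, $\sX'$ and $\sT$. We therefore get homomorphisms $\rho$ and $\rho'$, from $\Gamma$ and $\Gamma'$ to $\PGL_2(\overline\Q_l)$, that agree on $\Gamma_0$.

The image of $\rho$ is Zariski dense, because the geometric monodromy of $\V$ is semisimple and contains a nontrivial unipotent element. Consider the elements $\gamma\in\Lambda$ for which there is some $\widehat\rho(\gamma)$ with
\[
\rho(\gamma\eta\gamma^{-1})=\widehat\rho(\gamma)\,\rho(\eta)\,\widehat\rho(\gamma)^{-1}
\]
for all $\eta$ in a subgroup of finite index in $\Gamma$. By density, $\widehat\rho(\gamma)$ is unique. These elements form a group that contains $\Gamma$ and $\Gamma'$. So $\rho$ extends to a homomorphism $\widehat\rho$ on $\Lambda$.

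Identify $\overline\Q_l$ with $\C$. Then $\rho(\Gamma)$ is unbounded, since it contains a nontrivial unipotent element. We apply Margulis' superrigidity theorem for commensurators \cite[Chapter VII, \S5]{Ma}. It says that a Zariski dense homomorphism to $\PGL_2(\C)$, defined on a dense subgroup of the commensurator that contains $\Gamma$, and unbounded on $\Gamma$, extends continuously to $\PSL_2(\R)$. Hence $\rho$ is conjugate to the inclusion $\Gamma\subset\PGL_2(\Q)$.
\end{proof}

\end{document}
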